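\documentclass{amsart}
\usepackage{amssymb}

\def\Spec{\operatorname{Spec}}
\def\conv{\operatorname{conv}}
\def\Int{\operatorname{int}}
\def\zar{{\mathrm{zar}}}
\def\cO{\mathcal O}
\newcommand{\A}{\mathbb{A}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\fq}{{\mathfrak q}}
\newcommand{\fs}{{\mathfrak s}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{ex}[equation]{Example}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}

\begin{document}

\title[Toric schemes and the Bass--Quillen conjecture]
{Principal bundles on toric schemes and the \\
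Bass--Quillen conjecture in mixed characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every generically trivial torsor under a split reductive
group on an affine toric scheme over a field or a discrete valuation
ring is trivial. The toric scheme is allowed to degenerate, as
$x_1\cdots x_r=p$ does. We deduce the Bass--Quillen conjecture for
henselian regular local rings with semistable reduction, in every
dimension, and a non-abelian form of the Dilation theorem.
\end{abstract}

\subjclass[2020]{13C10, 14M25, 14L15, 19A13}
\keywords{Toric scheme, projective module, torsor, monoid algebra,
Bass--Quillen conjecture}

\maketitle
\tableofcontents

\section*{Introduction}

Let $B$ be a regular ring and let $M$ be a cancellative, torsionfree
commutative monoid without nontrivial units. Multiplication by $c\ge2$
on $M$ induces the \emph{dilation} $\theta_c$ of $B[M]$. The Dilation
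theorem asserts that, along any infinite sequence of dilations,
\begin{equation}\label{dilation}
K_*(B)\cong\varinjlim\nolimits_{\theta_c}K_*(B[M]).
\end{equation}
Gubeladze conjectured this and proved it in characteristic~0
\cite{Gu05,Gu08}. Corti\~nas, Haesemeyer, Walker and Weibel proved it
in positive characteristic \cite{CHWW1} and then in general
\cite{CHWW2}.

Behind \eqref{dilation} stands an older, unstable question: are the
bundles over $B[M]$ themselves extended from $B$? For vector bundles,
normal $M$ and a field $B$ this is Anderson's conjecture, proved by
Gubeladze \cite{Gu88}. For free $M$ and arbitrary regular $B$ it is the
\emph{Bass--Quillen conjecture}, which reduces to the case of local $B$.

The trace methods of \cite{CHWW1,CHWW2} see only stable isomorphism
classes, and the unstable theory has lagged behind in mixed
characteristic. The Bass--Quillen conjecture is known when $\dim B\le2$
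(Horrocks, Murthy, Quillen and Suslin; see \cite{Lam}), and when
$\dim B=3$ and $1/6\in B$ (Rao \cite{Rao}). In higher dimensions the
main result is that of Lindel and Popescu \cite{Li,Po}. It covers the
\emph{unramified} regular local rings, those which contain a field or in
which the residue characteristic $p$ is not in $\fm^2$, and its proof
depends on smoothness over a field or a discrete valuation ring. See
\cite{Ce} for a survey. The simplest rings beyond its reach are the
semistable rings
\[
\Z_p[[x_1,\dots,x_d]]/(x_1\cdots x_r-p),\qquad 2\le r\le d.
\]
Our main result (\ref{BQ} below) settles the conjecture for all of them.

\begin{thm}\label{BQ-intro}
Let $B$ be a regular local ring of mixed characteristic $(0,p)$.
Suppose that $p=\epsilon x_1^{a_1}\cdots x_r^{a_r}$, where $\epsilon$ is
a unit, $x_1,\dots,x_r$ is part of a regular system of parameters, and
$\gcd(a_1,\dots,a_r)=1$. Then every finitely generated projective
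$B[t_1,\dots,t_n]$-module is free in each of the following cases:
\begin{enumerate}
\item $B$ is henselian, for example complete;
\item $r\le2$;
\item $r=3$ and $p\ge5$.
\end{enumerate}
\end{thm}

There is no restriction on the dimension of $B$, on its residue field or
on the rank of the module. We do not prove the conjecture for all
ramified regular rings, and for $r\ge4$ we have not been able to remove
the henselian hypothesis; Remark \ref{remaining} isolates the missing
case.

Theorem \ref{BQ-intro} is deduced from a global statement about the
toric schemes of \cite[IV.3]{KKMS}, in which the uniformizer of the base
is one of the monomials. It holds for every split reductive group $G$,
and is proved as Theorem \ref{toric}.

\begin{thm}\label{toric-intro}
Let $\pi$ be a prime element of a principal ideal domain $R$. Let $M$ be
a normal affine monoid and let $m\in M$ be a nonunit which is primitive
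in the group completion of $M$. Then every generically trivial
$G$-torsor over $R[M]/(\chi^m-\pi)$ is trivial.
\end{thm}

Ordinary monoid algebras are a special case. For them and $G=GL_n$ this
is Gubeladze's theorem. For polynomial and Laurent polynomial rings over
a field it is contained in work of Raghunathan \cite{Ra} and Stavrova
\cite{St}; see also \cite{AHW,Ce}. As far as we know, Theorem
\ref{toric-intro} is new for general $G$ even over $\mathbb C$. It
implies that all principal $G$-bundles on a complex affine toric variety
with a fixed point are trivial (Corollary \ref{char0}). It also gives
the following non-abelian form of \eqref{dilation} (see \ref{monoids}).

\begin{thm}\label{monoid-intro}
Let $B$ be a regular ring whose local rings are unramified, or a ring as
in Theorem \ref{BQ-intro}(1). Let $M$ be a cancellative, torsionfree
monoid without nontrivial units. Then
\[
H^1_\zar(B,G)\cong\varinjlim\nolimits_{\theta_c}H^1_\zar(B[M],G).
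\]
If $M$ is seminormal, then already $H^1_\zar(B,G)\cong H^1_\zar(B[M],G)$.
\end{thm}

The proof of Theorem \ref{toric-intro} follows the plan of Gubeladze's
pyramidal descent \cite{Gu88}, as presented in \cite{Sw} and
\cite[Chapter 8]{BG}: one shrinks the cone of $M$ until it fits inside a
unimodular cone. Three things have to be changed. First, our rings have
in general no positive grading and no retraction onto their special
fibers, so the graded local-global principle which drives each step of
his argument is unavailable. We instead realize the step as a birational
contraction with fiber $\PP^1$, and descend the torsor globally along
it. This works for every $G$. Second, the cone must contain $m$
throughout, so the combinatorics needs a marked point. Third, the
induction on the rank passes through ramified extensions of the base
ring. Although Theorem \ref{BQ-intro} concerns regular rings only, the
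intermediate cones are singular, and the proof needs them.

The paper is organized as follows. Section \ref{sec:rings} introduces
toric rings. Section \ref{sec:torsors} recalls patching for torsors and
proves a form of Horrocks' theorem. Section \ref{sec:polytopes} contains
the combinatorics, and Section \ref{sec:descent} the descent step,
Proposition \ref{pyramid}, which is the technical core. Theorem
\ref{toric-intro} is proved in Section \ref{sec:toric}. In Section
\ref{sec:BQ} we combine it with a logarithmic version of Lindel's
argument to prove Theorems \ref{BQ-intro} and \ref{monoid-intro}.

\section{Toric rings}\label{sec:rings}

Rings and monoids are commutative. A monoid is \emph{affine} if it is a
finitely generated submonoid of a lattice, and \emph{positive} if it has
no nontrivial units. Cones, polytopes, and linear or affine functions
are rational, and cones are polyhedral. We write $\R_+=[0,\infty)$.

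Let $\pi$ be a prime element of a principal ideal domain $R$, and set
$k=R/\pi$. Let $L$ be a lattice of rank $n\ge1$ and let $m\in L$ be
primitive. For a cone $C\subset L_\R$ we write $R[C]$ for the monoid
algebra of $C\cap L$, with monomials $\chi^c$. If $m\in C$ we set
\[
A_C=R[C]/(\chi^m-\pi).
\]

\begin{defn}
If $C$ spans $L_\R$, $m\in C$ and $-m\notin C$, we call $A_C$ a
\emph{toric ring of rank $n$} over $R$.
\end{defn}

\begin{ex}\label{examples}
Let $M$ be a normal affine monoid of rank $d$.

(a) $R$ is the toric ring of rank $1$. If $A$ is toric of rank $n$, then
$A[M]$ is toric of rank $n+d$.

(b) If $F$ is a field and $M$ is not a group, then
$F[M]=F[x][M]/(\chi^m-x)$ is toric of rank $d$ over $F[x]$. Here $m$ is
any primitive nonunit of $M$.

(c) If $\gcd(a_i)=1$, then
$R[x_1,\dots,x_r]/(x_1^{a_1}\cdots x_r^{a_r}-\pi)$ is toric of rank $r$.
\end{ex}

The ring $A_C$ is graded by $L/\Z m$. A coset of $\Z m$ meets $C$ in the
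empty set, in a half-line $c+\N m$ or in a line $c+\Z m$. The
corresponding graded piece is $0$, $R\chi^c$ or $R[1/\pi]\chi^c$. Hence
$A_C$ is a subring of the domain $A_{L_\R}\cong R[1/\pi][\Z^{n-1}]$, and
\begin{equation}\label{intersect}
A_C\cap A_{C'}=A_{C\cap C'}.
\end{equation}
All cones which span $L_\R$ give the same field of fractions.

If $H$ is a half-space containing $m$, then $A_H$ is either
$R[1/\pi][\Z^{n-2}][y]$ or $R[\Z^{n-1}][y]/(\epsilon y^e-\pi)$ with
$\epsilon$ an invertible monomial. It is regular, because $A_H/y$ and
$A_H[1/y]$ are. By \eqref{intersect}, toric rings are normal.

Let $\Sigma$ be a union of faces of $C$. We write $R[\Sigma]$ for the
quotient of $R[C]$ by the monomials outside $\Sigma$, and set
$A_\Sigma=R[\Sigma]/(\chi^m-\pi)$. For a face $\Phi$ containing $m$ this
agrees with the earlier notation. For a face not containing $m$ we have
$A_\Phi=k[\Phi]$. If $\Phi$ is a facet, the description of $A_H$ shows
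that the kernel of $A_C\to A_\Phi$ is a prime of height one.

Suppose that $C$ is pointed. Then $R[\Sigma]$ is $R$-free and positively
graded, so $\chi^m-\pi$ is a nonzerodivisor on it. The Mayer--Vietoris
sequence of the rings $R[\Sigma]$ therefore stays exact modulo
$\chi^m-\pi$:
\begin{equation}\label{MV}
0\to A_{\Sigma\cup\Sigma'}\to A_\Sigma\times A_{\Sigma'}\to
A_{\Sigma\cap\Sigma'}\to0.
\end{equation}

For any ring $S$, let $S\langle u\rangle$ denote the localization of
$S[u]$ at the monic polynomials. The ring $R\langle u\rangle$ is again a
principal ideal domain \cite[IV.1]{Lam}.

\begin{lem}\label{monic}
Let $A_C$ be toric of rank $n$. Let $v\in C$ be a primitive lattice
vector with $-m\notin C+\R v$, and set $u=\chi^v$. Then
$A_C\otimes_{R[u]}R\langle u\rangle$ is a toric ring of rank $n-1$, over
another principal ideal domain.
\end{lem}

\begin{proof}
Write $L=\Z v\oplus L_1$ and $C+\R v=\R v\times D$. Write $m=av+em_1$
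with $m_1\in L_1$ primitive and $e\ge1$. Then $\gcd(a,e)=1$, $m_1\in D$
and $-m_1\notin D$. We have
\[
A_C[1/u]=T[D]/(\chi^{m_1}-y),\qquad T=R[u^{\pm1},y]/(u^ay^e-\pi).
\]
The ring $T$ is the toric ring of a half-plane, so it is a domain. Since
$T/y=k[u^{\pm1}]$ is a domain and $T[1/y]\cong R[1/\pi][\Z]$ is
factorial, $T$ is factorial. Its localization
$R_1=T\otimes_{R[u]}R\langle u\rangle$ is finite over
$R\langle u\rangle$, so it has dimension at most one. Thus $R_1$ is a
principal ideal domain, and $y$ is prime in it because $R_1/y=k(u)$. The
ring in the statement is $R_1[D]/(\chi^{m_1}-y)$.
\end{proof}

\section{Torsors}\label{sec:torsors}

Fix a split reductive group $G$ over $\Z$. A \emph{torsor} will mean a
$G$-torsor; it is smooth and affine over its base. A torsor over a
domain is \emph{generically trivial} if it is trivial over the field of
fractions. For $G=GL_n$ torsors are projective modules of rank $n$, and
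this condition is automatic.

\subsection{Patching}
Torsors and their isomorphisms commute with filtered colimits of rings.
We shall also use three standard facts.
\begin{itemize}
\item[(P1)] \emph{Milnor patching.} Let
$\Lambda=\Lambda_1\times_{\Lambda_0}\Lambda_2$ with
$\Lambda_1\to\Lambda_0$ onto. Then torsors over $\Lambda$ are equivalent
to pairs of torsors over $\Lambda_1$ and $\Lambda_2$ with an isomorphism
over $\Lambda_0$.
\item[(P2)] \emph{Formal patching.} Let $\Lambda\to\Lambda'$ be flat,
and let $h\in\Lambda$ satisfy $\Lambda/h\cong\Lambda'/h$. Then torsors
over $\Lambda$ are equivalent to pairs of torsors over $\Lambda'$ and
$\Lambda[1/h]$ with an isomorphism over $\Lambda'[1/h]$.
\item[(P3)] \emph{Quillen patching.} Let
$\Lambda=\bigoplus_{i\ge0}\Lambda_i$ be graded. A torsor over $\Lambda$
is extended from $\Lambda_0$ if this holds after localizing at each
maximal ideal of $\Lambda_0$.
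\end{itemize}
The first two follow from the corresponding statements for flat modules,
\cite[2.2]{Fe} and \cite[Tag 05ES]{Stacks}, applied to the coordinate
ring of the torsor. For polynomial rings (P3) is \cite[3.2.5]{AHW}. The
graded case follows by the Swan--Weibel trick: pull back along the map
$\Lambda\to\Lambda[t]$ which multiplies $\Lambda_i$ by $t^i$, and
compare $t=0$ with $t=1$.

\begin{lem}\label{PID}
A generically trivial torsor over a principal ideal domain is trivial.
Hence a generically trivial torsor over a normal noetherian domain stays
generically trivial modulo any prime of height one.
\end{lem}

\begin{proof}
The quotient of the torsor by a Borel subgroup is proper, so a generic
section of it extends. Thus the torsor reduces to the Borel subgroup.
This group is an iterated extension of copies of $\mathbb G_m$ and
$\mathbb G_a$, which have no nontrivial torsors over a principal ideal
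domain.
\end{proof}

The next argument is essentially that of Vorst \cite{Vo}.

\begin{lem}\label{retract}
Let $\rho_1,\dots,\rho_s$ be commuting idempotent endomorphisms of a
ring $\Lambda$, and set $I=\bigcap\ker\rho_i$. Then
$G(\Lambda)\to G(\Lambda/I)$ is onto.
\end{lem}

\begin{proof}
Each $\rho_i$ induces a map $\Lambda/I\to\Lambda$. Given
$g_0\in G(\Lambda/I)$, define $g_i=g_{i-1}\rho_i(g_{i-1})^{-1}$ in
$G(\Lambda/I)$. By induction $\rho_j(g_i)=1$ for $j\le i$, so $g_s=1$.
Hence $g_0$ is a product of the elements $\rho_i(g_{i-1})$, which come
from $G(\Lambda)$.
\end{proof}

\subsection{A Horrocks theorem}
The following lemma plays the role of Roberts' generalization of
Horrocks' theorem \cite[IV.4]{Lam} in Gubeladze's proof.

\begin{lem}\label{horrocks}
Let $\fs$ be a maximal ideal of a noetherian ring $S$, with residue
field $\kappa$. Let $\phi:Y\to\PP^1_S$ be a finite morphism with
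$H^0(Y,\cO_Y)=S$, and let $X$ be the inverse image of
$\A^1_S=\Spec S[u]$. Suppose there are ideals
$J_1\supset J_2\supset\cdots$ of $\cO_Y$ such that
\begin{enumerate}
\item $J_1J_i\subset J_{i+1}$, and the $J_i$ define the $\fs$-adic
topology;
\item $\phi$ maps $V(J_1)$ isomorphically onto $\PP^1_\kappa$;
\item $H^1(Y,J_i/J_{i+1})=0$ for all $i\ge1$.
\end{enumerate}
Let $E$ be a torsor on $X$ which becomes trivial on inverting a monic
polynomial $h\in S[u]$. Then $E$ extends to a torsor $\bar E$ on $Y$
which, over some open neighborhood $U\subset\Spec S$ of $\fs$, is the
pullback of a torsor on $U$.
\end{lem}

\begin{proof}
Choose a section $\tau$ of $E$ over $X[1/h]$. By Lemma \ref{PID}, $E$
has a section $\sigma$ over $\A^1_\kappa$. Write $\sigma=\tau g$ with
$g\in G(\kappa(u))$. This group is generated by the root groups and the
split maximal torus, which normalizes them. The map
$S\langle u\rangle\to\kappa(u)$ is onto, and every nonzero rational
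function is a constant times the image of a unit. Hence $g=g_1g_0$,
where $g_1$ lifts to $G(S\langle u\rangle)$ and $g_0\in G(\kappa)$.
After changing $\tau$, $\sigma$ and $h$, we may assume that $g=1$.

The zero locus $Z$ of $h$ in $X$ is finite over $S$, so it is closed in
$Y$. Use $\tau$ to glue $E$ to the trivial torsor on $Y\setminus Z$. The
result $\bar E$ has a section over $V(J_1)$. The obstruction to
extending a section from $V(J_i)$ to $V(J_{i+1})$ lies in
$H^1(Y,\operatorname{Lie}G\otimes J_i/J_{i+1})=0$. So there is a formal
section. By \cite[5.4.1]{EGA}, $\bar E$ becomes trivial after base
change to the $\fs$-adic completion $\hat S$.

Set $E'=\Spec H^0(\bar E,\cO)$. Its formation commutes with flat base
change and $H^0(Y,\cO_Y)=S$, so $E'_{\hat S}\cong G_{\hat S}$
equivariantly. By faithful flatness $E'$ is a torsor over $S_\fs$. There
the equivariant map $\bar E\to E'\times_SY$ is a map of torsors, hence
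an isomorphism. These data spread out to a neighborhood of $\fs$.
\end{proof}

\section{Shrinking polytopes}\label{sec:polytopes}

\begin{defn}
A \emph{cut} of a polytope $Q$ is a polytope $Q\cap\{\ell\ge0\}$, where
$\ell$ is an affine function which is negative at exactly one vertex of
$Q$. It may have smaller dimension or be empty. A \emph{chain in $P$} is
a finite sequence of polytopes contained in $P$, each of which either
contains its predecessor or is a cut of it.
\end{defn}

The following is a version with a marked point of Gubeladze's lemma on
admissible sequences of polytopes (see \cite[Chapter 8]{BG}).

\begin{lem}\label{chain}
Let $P$ be a polytope.
\begin{enumerate}
\item There is a chain in $P$ from $P$ to the empty set.
\item Let $z\in P$ be a rational point and $W$ a neighborhood of $z$ in
$P$. There is a chain in $P$ from $P$ to a subset of $W$, all of whose
members are neighborhoods of $z$ in $P$.
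\end{enumerate}
\end{lem}

\begin{proof}
Both statements are clear for a point, and we use induction on $\dim P$.

Let $\Phi$ be a proper face of $P$, and let $K\subset P$ be a polytope
disjoint from $\Phi$. We claim that there is a chain in $P$ from $P$ to
a polytope disjoint from $\Phi$, all of whose members contain $K$.
Choose a chain $\Phi=\Phi_0,\dots,\Phi_s=\emptyset$ in $\Phi$. We
construct $Q_i\supset K$ with $Q_i\cap\Phi=\Phi_i$, starting from
$Q_0=P$. If $\Phi_{i+1}\supset\Phi_i$, take
$Q_{i+1}=\conv(Q_i\cup\Phi_{i+1})$. Otherwise $\Phi_{i+1}$ is the cut of
$\Phi_i$ by some $\ell$. Choose an affine function $\delta\ge0$ on $P$
which vanishes exactly on $\Phi$. For large $j$, the function
$\ell+j\delta$ is positive on $K$ and at the vertices of $Q_i$ outside
$\Phi$. Let $Q_{i+1}$ be the cut which it defines. This proves the
claim.

Set $P_\lambda=z+\lambda(P-z)$. Apply the claim with $K=P_{1/2}$ to a
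facet not containing $z$. Next apply it inside the resulting polytope,
to its intersection with another such facet of $P$, and so on. We reach
a polytope which meets no facet of $P$ not containing $z$. It lies in
$P_\lambda$ for some rational $\lambda<1$. Thus there is a chain from
$P$ to $P_\lambda$ whose members contain $P_{1/2}$. Concatenating its
images under the homotheties of ratio $\lambda^j$ proves (2).

For (1), take $z$ in the relative interior of a simplex
$\Delta\subset P$ of the same dimension as $P$. By (2) there is a chain
from $P$ to $\Delta$. A facet of $\Delta$ is a cut of $\Delta$, and
induction applies to it.
\end{proof}

\section{Pyramidal descent}\label{sec:descent}

In this section $A_C$ is a toric ring of rank $n\ge2$ with $C$ pointed,
and $E$ is a generically trivial torsor over it. We make the following
inductive assumption.
\begin{equation}\label{hyp}
\text{Generically trivial torsors over toric rings of rank $n-1$ are
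trivial.}
\end{equation}
Let $D\subset C$ be a cone which spans $L_\R$ and contains $m$. We say
that $E$ \emph{descends to $D$} if it is extended from a torsor over
$A_D$. That torsor is generically trivial, since $A_D$ and $A_C$ have
the same field of fractions.

\begin{lem}\label{interior}
The torsor $E$ descends to a cone generated by $m$ and finitely many
interior points of $C$.
\end{lem}

\begin{proof}
List the facets $\Phi_1,\Phi_2,\dots$ of $C$ so that those containing
$m$ come first. Each $A_{\Phi_j}$ is toric of rank $n-1$; when
$m\notin\Phi_j$ this is Example \ref{examples}(b). By Lemma \ref{PID}
and \eqref{hyp}, $E$ is trivial over $A_{\Phi_j}$.

Suppose that $E$ is trivial over $A_\Sigma$, where
$\Sigma=\Phi_1\cup\dots\cup\Phi_{j-1}$. For $i<j$, let $\rho_i$ be the
endomorphism of $R[\Phi_j]$ which kills the monomials outside $\Phi_i$
and fixes the others. It fixes $\chi^m-\pi$, because either
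$m\in\Phi_i\cap\Phi_j$ or $\chi^m=0$ in $R[\Phi_j]$. So the $\rho_i$
induce commuting idempotent endomorphisms of $A_{\Phi_j}$, with images
$A_{\Phi_i\cap\Phi_j}$. By \eqref{MV} and Lemma \ref{retract}, the map
$G(A_{\Phi_j})\to G(A_{\Sigma\cap\Phi_j})$ is onto. We may therefore
choose sections over $A_\Sigma$ and $A_{\Phi_j}$ which agree, and by
(P1) $E$ is trivial over $A_{\Sigma\cup\Phi_j}$.

Thus $E$ is trivial over $A_{\partial C}=A_C/I$, where $I$ is the
$R$-span of the interior monomials. Apply (P1) to
$R+I=A_C\times_{A_C/I}(R+I)/I$. It shows that $E$ is extended from
$R+I$. This ring is the directed union of the $A_D$ with $D$ as in the
statement.
\end{proof}

\begin{prop}\label{pyramid}
Let $\ell$ be a linear function which is negative on exactly one
extremal ray of $C$. Suppose that $C'=C\cap\{\ell\ge0\}$ spans $L_\R$
and contains $m$. If $m$ is interior to $C$, or if $R$ is local, then
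$E$ descends to $C'$.
\end{prop}

\begin{proof}
Let $v$ be the primitive generator of the ray on which $\ell<0$, and set
$u=\chi^v$. Note that $C=C'+\R_+v$.

\noindent{\bf Step 1:} We reduce to a cut in general position. By Lemma
\ref{interior}, $E$ descends to a cone generated by $m$ and interior
points $c_i$. If $m$ is interior, we count it among the $c_i$. Since
$\Int C=\Int C'+\R_+v$, we may write $c_i=c_i'+t_iv$ with $t_i\ge0$ and
$c_i'$ a rational point of $\Int C'$. So $E$ descends to the cone
generated by $v$, $m$ and the $c_i'$. Replace $C$ by this cone. Now
$\ell$ vanishes on no extremal ray of $C$, with one possible exception:
when $R$ is local, $\R_+m$ may be an extremal ray with $\ell(m)=0$.

\noindent{\bf Step 2:} We construct a contraction. Set $C_1=C+\R v$ and
$C_\infty=C_1\cap\{\ell\ge0\}$. A point of $C_1$ has the form $c'+tv$
with $c'\in C'$, and if $\ell\le0$ at this point then $t\ge0$. Hence
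$C_1\cap\{\ell\le0\}\subset C$. It follows that
\begin{equation}\label{cones}
C\cup C_\infty=C_1,\qquad C\cap C_\infty=C',\qquad C_\infty=C'-\R_+v.
\end{equation}
Glue $X=\Spec A_C$ and $X_\infty=\Spec A_{C_\infty}$ along
$\Spec A_{C_1}$ to obtain a scheme $Y$ over $S=A_{C'}$. The function $u$
defines a morphism $Y\to\PP^1_S$. It is finite, since each lattice point
of $C$ (resp.\ $C_\infty$) has a multiple in $(C'\cap L)+\N v$
(resp.\ $(C'\cap L)-\N v$). By \eqref{intersect}, $H^0(Y,\cO_Y)=S$.

\noindent{\bf Step 3:} We apply Lemma \ref{horrocks}. Let $\fs\subset S$
be generated by the monomials $\chi^c$ with $c\ne0$. It contains $\pi$,
and $S/\fs=k$. Choose an integral linear function $w\ge0$ on $C$ which
vanishes exactly on $\R_+v$. Then $w>0$ on $C'\setminus\{0\}$, and in
particular $w(m)>0$. Let $J_i\subset\cO_Y$ be generated on each chart by
the $\chi^c$ with $w(c)\ge i$.

We have $\fs\cO_Y\subset J_1\subset\sqrt{\fs\cO_Y}$, by the remark on
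multiples in Step 2. Also $J_{bi}\subset J_1^i\subset J_i$, where $b$
bounds $w$ on generators of the two monoids. This gives (1). For each
of the cones $C$, $C_\infty$ and $C_1$, the grading by $L/\Z m$ shows
that its monomials with $w=i$ form a $k$-basis of the sections of
$J_i/J_{i+1}$. For $i=0$ this gives (2). Since $C\cup C_\infty=C_1$, the
\v Cech differential of $J_i/J_{i+1}$ is onto, which gives (3).

Since $w(m)>0$, we have $-m\notin C_1$. By Lemma \ref{monic} and
\eqref{hyp}, $E$ becomes trivial on inverting a monic polynomial in $u$.
We obtain an extension $\bar E$ of $E$ to $Y$, a neighborhood $U$ of
$\fs$, and a torsor $E_U$ on $U$ whose pullback is $\bar E$ over $U$.

\noindent{\bf Step 4:} We show that $f:Y\to\Spec S$ is an isomorphism
away from a closed subset $Z$ of $\Spec S$ contained in $U$. Let $c\ne0$
be a lattice point of $C'$. In the exceptional case of Step 1, assume
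also that $c\notin\R_+m$. If $\ell(c)>0$, then $jc+v\in C_\infty$ for
large $j$, so $Y[1/\chi^c]\subset X$. If $\ell(c)=0$, write $c$ as a
nonnegative combination of the extremal generators of $C$. By Step 1 the
coefficient of $v$ is positive. Then $jc-v\in C$ for large $j$, so
$Y[1/\chi^c]\subset X_\infty$. In both cases $Y[1/\chi^c]$ is affine,
and hence equal to $\Spec S[1/\chi^c]$.

Let $Z$ be the common zero locus of these $\chi^c$. It is $\{\fs\}$, or
in the exceptional case the spectrum of the local ring $R$, with closed
point $\fs$. Either way $Z\subset U$. The torsor $E_U$ on $U$ and the
torsor $\bar E$ on $\Spec S\setminus Z$ therefore glue to a torsor over
$S$. Its pullback to $Y$ is $\bar E$, so its pullback to $X$ is $E$.
\end{proof}

\section{Torsors over toric rings}\label{sec:toric}

\begin{thm}\label{toric}
Every generically trivial torsor over a toric ring is trivial.
\end{thm}

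\begin{proof}
Let $E$ be such a torsor over $A_C$. We use induction on the rank $n$.
The case $n=1$ is Lemma \ref{PID}, so let $n\ge2$ and assume
\eqref{hyp}.

\noindent{\bf Step 1:} We may assume that $C$ is pointed. Suppose that
$\pm v\in C$ with $v$ primitive, and set $u=\chi^v$. Since
$m\notin\R v$, there is a linear function $\ell$ with
$\ell(v)<0\le\ell(m)$. The cone $C'=C\cap\{\ell\ge0\}$ has a smaller
lineality space, and $A_C$ is obtained from $A_{C'}$ by inverting
$u^{-1}$. By Lemma \ref{monic} and \eqref{hyp}, $E$ becomes trivial on
inverting a monic polynomial $h(u)$, say of degree $d$. The elements
$u^{-1}$ and $u^{-d}h(u)$ generate the unit ideal of $A_{C'}$. So $E$
extends to $A_{C'}$, by gluing it to a trivial torsor. Now repeat.

From now on we represent subcones of $C$ by their sections with an
affine hyperplane. Let $P$ be the polytope representing $C$, and $z$ the
point representing $\R_+m$. Consider a chain in $P$ which starts at $P$
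and whose members have full dimension and contain $z$. By Proposition
\ref{pyramid}, $E$ descends to its last member, provided that $R$ is
local or that $z$ is interior to all the earlier members.

\noindent{\bf Step 2:} We may assume that $z$ is a vertex. If $z$ is
interior to $P$, Lemma \ref{chain}(2) lets us descend to a simplex with
$z$ in its interior. One more cut, by the hyperplane through $z$
parallel to a facet, puts $z$ on the boundary. When $z$ is on the
boundary, the cone given by Lemma \ref{interior} has $\R_+m$ as an
extremal ray.

\noindent{\bf Step 3:} We may assume in addition that $R$ is local. An
integral linear function which is nonnegative on $C$ and vanishes
exactly on $\R_+m$ grades $A_C$, with $R$ in degree $0$. By (P3) and
Lemma \ref{PID}, it suffices to show that $E$ is trivial over
$A_C\otimes R_\fp$ for each maximal ideal $\fp$. For $\fp=(\pi)$ this is
the toric ring of $C$ over $R_\fp$. For $\fp\ne(\pi)$ it is
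$R_\fp[\bar C]$, where $\bar C$ is the image of $C$ in $L_\R/\R m$. This
is the toric ring over $R_\fp$ of the pointed cone $\R_+\times\bar C$,
which has rank $n$ and whose marked ray is extremal.

\noindent{\bf Step 4:} We descend to a polynomial ring. Any unimodular
subdivision of $C$ contains a cone $C_0$ generated by a basis of $L$
which includes $m$. Let $P_0\subset P$ be the corresponding simplex.
Choose a hyperplane $H$ which strictly separates $z$ from the other
vertices of both $P$ and $P_0$. For $Q\subset H$, write $z*Q$ for
$\conv(\{z\}\cup Q)$.

The pyramid $z*(P\cap H)$ is a neighborhood of $z$ in $P$, so $E$
descends to it by Lemma \ref{chain}(2). Apply that lemma again, to
$P\cap H$ and a relative interior point of $P_0\cap H$. We get a chain
$(Q_i)$ in $P\cap H$ whose members span $H$ and whose last member lies
in $P_0$. The pyramids $z*Q_i$ also form a chain, since a function
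defining a cut of $Q_i$ can be extended by $\ell(z)=0$. Hence $E$
descends to $C_0$.

\noindent{\bf Step 5:} We have $A_{C_0}=S[u]$, where $S$ is a polynomial
ring over $R$ in $n-2$ variables. By Lemma \ref{monic} and \eqref{hyp},
the descended torsor becomes trivial on inverting a monic polynomial in
$u$. Apply Lemma \ref{horrocks} at each maximal ideal $\fs$ of $S$, with
$Y=\PP^1_S$ and $J_i=\fs^i\cO_Y$. By (P3), the torsor is extended from
its restriction to $u=0$. That restriction is trivial by Lemma \ref{PID}
and \eqref{hyp}.
\end{proof}

\begin{cor}\label{char0}
Let $F$ be a field of characteristic $0$ and $M$ a positive normal
affine monoid. A torsor over $F[M]$ is trivial if and only if its fiber
at the torus fixed point is trivial. In particular, all torsors over
$F[M]$ are trivial if $F$ is algebraically closed.
\end{cor}

\begin{proof}
Embed $M$ in a free monoid with the same group completion. This gives a
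birational map $\A^d_F\to\Spec F[M]$ which sends the origin to the fixed
point. In characteristic $0$, torsors on the affine line over a field
are constant \cite{RR}. Applying this to one variable at a time, we see
that a torsor on $\A^d_F$ which is trivial at the origin is generically
trivial. Now use Theorem \ref{toric} and Example \ref{examples}(b).
\end{proof}

\section{The Bass--Quillen conjecture}\label{sec:BQ}

Until Theorem \ref{monoids}, we fix a positive normal affine monoid $M$
and a positive grading on it.

\begin{defn}
A domain $B$ has \emph{property} (H) if every generically trivial torsor
over $B[M]$ whose restriction along $B[M]\to B$ is trivial is itself
trivial.
\end{defn}

For $G=GL_j$ and local $B$, this says that projective $B[M]$-modules of
rank $j$ are free. Part (3) of the next lemma is Roitman's argument
\cite{Ro}.

\begin{lem}\label{formal}
\begin{enumerate}
\item Fields and toric rings have property \textup{(H)}.
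\item Property \textup{(H)} passes to filtered colimits of domains.
\item If $B$ has property \textup{(H)}, so do its localizations.
\item If $B_\fm$ has property \textup{(H)} for all maximal ideals $\fm$,
so does $B$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) follows from Theorem \ref{toric} and Example \ref{examples}.
Part (2) holds because a generically trivial torsor becomes trivial on
inverting a single nonzero element. Part (4) follows from (P3).

For (3), let $B'$ be a localization of $B$. By (P1), a torsor over
$B'[M]$ which is trivial over $B'$ is extended from the subring
$B+B'[M]_{>0}$. This subring is the directed union of the rings
$B[\chi^c/s^{\deg c}:c\in M]\cong B[M]$, where $s$ runs over the
inverted elements. All these rings have the same field of fractions.
\end{proof}

\subsection{\'Etale neighborhoods}
An \emph{\'etale neighborhood} of a local ring $A$ is a local,
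essentially \'etale homomorphism $A\to B$ inducing an isomorphism of
residue fields. It has the form $B=(A[y]/\phi)_{(\fm,y)}$, where
$h=\phi(0)$ lies in $\fm$ and $\phi'(0)$ is a unit. Hence
$A/h\cong B/h$. This observation and its use in the next lemma are due
to Lindel \cite{Li}.

\begin{lem}\label{lindel}
Let $B$ be a filtered colimit of local rings $B_i$ along local,
essentially \'etale maps. Suppose that each $B_i$ is an \'etale
neighborhood of a normal noetherian local domain $A_i$ with property
\textup{(H)}. If $B_\fq$ has property \textup{(H)} for every nonmaximal
prime $\fq$, then so does $B$.
\end{lem}

\begin{proof}
Let $E$ be a generically trivial torsor over $B[M]$, with a section
$\sigma$ over $B$. We may assume that these data come from a torsor
$E_i$ over $B_i[M]$ with the same properties. Let $s_1,\dots,s_d$
generate the maximal ideal of $B_i$; they generate that of every later
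ring too. By Lemma \ref{formal}(4), $E$ is trivial over each
$B[1/s_j][M]$. After increasing $i$, the torsor $E_i$ is trivial over
each $B_i[1/s_j][M]$.

Choose $h$ in the maximal ideal of $A_i$ with $A_i/h\cong B_i/h$. If
$h=0$ then $A_i=B_i$ and we are done. Otherwise, by (P3), $E_i$ has a
section over $B_i[1/h][M]$, and we may take it to extend $\sigma$. By
(P2), $E_i$ is extended from a torsor over $A_i[M]$ which is trivial
over $A_i[1/h][M]$ and over $A_i$. That torsor is trivial by hypothesis.
\end{proof}

Lindel produces \'etale neighborhoods by a change of coordinates. To
preserve the equation $\chi^m=\pi$, we need a multiplicative change of
coordinates.

\begin{lem}\label{coordinates}
Let $F$ be a perfect field and $e\ge1$. Let $S$ be a local ring of
positive dimension which is essentially \'etale over
$F[y_1^{\pm1},\dots,y_d^{\pm1}]$. Suppose that its residue field
$\kappa$ is infinite or that $e=1$. Then there are an index $j$ and a
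unit $w\in S$ such that, after $y_j$ is replaced by $y_jw^e$, the ring
$S$ is an \'etale neighborhood of a local ring of
$F[y_1^{\pm1},\dots,y_d^{\pm1}]$.
\end{lem}

\begin{proof}
Since $F$ is perfect, the sequence
\[
0\to\fm/\fm^2\to\Omega_{S/F}\otimes\kappa\to\Omega_{\kappa/F}\to0
\]
is exact. As $\fm\ne\fm^2$, there are $z\in\fm$ and $j$ such that
$\partial z/\partial y_j$ is a unit. The $d\bar y_i$ with $i\ne j$ then
span $\Omega_{\kappa/F}$. So $\kappa$ is finite and separable over
$F'=F(\bar y_i:i\ne j)$.

There is an $\omega\in\kappa^\times$ with $\kappa=F'(\bar y_j\omega^e)$.
For $e=1$ this is the primitive element theorem. If $F'$ is infinite, a
general $\omega$ will do. Indeed, distinct $F'$-embeddings
$\alpha,\beta$ of $\kappa$ into an algebraic closure are independent
linear forms on $\kappa$, so
$\alpha(\bar y_j)\alpha(\omega)^e-\beta(\bar y_j)\beta(\omega)^e$ is a
nonzero polynomial in the coordinates of $\omega$.

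Lift $\omega$ to $w\in S$. After subtracting a multiple of $z$, we may
assume that $\partial w/\partial y_j\in\fm$. Then
$\partial(y_jw^e)/\partial y_j$ is a unit, so the new coordinates are
still \'etale.
\end{proof}

\subsection{Log smooth local rings}
Let $A_0$ be either a perfect field, or the toric ring $A_D$ of a
pointed cone $D$ over a discrete valuation ring $V$ of characteristic
$0$ with perfect residue field $k$. In the second case we call a local
$A_0$-algebra \emph{centered} if the monomials $\chi^c$ with $c\ne0$ map
to its maximal ideal. In the first case all local $A_0$-algebras are
called centered.

Set $A=A_0[\Z^s]$. In the first case $\Spec A$ is its own only
\emph{stratum}. In the second case $A=A_C$ with $C=D\times\R^s$, and the
\emph{stratum} of a face $\Phi$ of $C$ is the locus where the
nonvanishing monomials are exactly those of $\Phi$. It is open in
$\Spec A_\Phi$. It is a split torus over $V[1/\pi]$ if $m\in\Phi$, and
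over $k$ otherwise.

\begin{prop}\label{strata}
Let $B$ be a centered local ring of an \'etale $A$-algebra, or the
henselization of such a ring. Call a prime of $B$ \emph{special} if it
lies over the generic point of a stratum.
\begin{enumerate}
\item If $B_\fq$ has property \textup{(H)} for all special $\fq$, then
so does $B$.
\item In the henselized case, $B_\fq$ has property \textup{(H)} for all
special $\fq$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) We show by induction on the height of $\fq$ that every $B_\fq$ has
property (H). Let $\fq$ be a prime which is not special. The ring
$B_\fq$ is a filtered colimit of local rings $B'$ of \'etale
$A$-algebras. By Lemmas \ref{formal} and \ref{lindel}, it suffices to
make each $B'$ an \'etale neighborhood of a local ring of $A$, possibly
by a new map $A\to B'$. If $A_0$ is a field, this is Lemma
\ref{coordinates} with $e=1$.

Otherwise, let $\fq$ lie over the stratum of $\Phi$, and let $I$ be the
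kernel of $A\to A_\Phi$. The stratum has coordinates $y_i=\chi^{c_i}$,
where $c_1,\dots,c_d,m$ are linearly independent. So for some $e\ge1$
there are homomorphisms $\lambda_j:L\to\Z$ with $\lambda_j(m)=0$ and
$\lambda_j(c_i)=e\delta_{ij}$. If the residue field of $B'$ is finite,
then $B/\fq$ is algebraic over a finite field and $\fq$ is maximal.
Since $B$ is centered, we then have $\Phi=0\times\R^s$ and may take
$e=1$.

Thus Lemma \ref{coordinates} applies to $B'/IB'$. Let $j$ be the index
which it provides, and lift the unit to $w\in B'$. Because
$\lambda_j(m)=0$, there is a $V$-algebra map
\[
\psi:A\to B',\qquad\psi(\chi^c)=w^{\lambda_j(c)}\chi^c.
\]
Let $\fp$ be the inverse image of the maximal ideal. We have
$\psi(I)B'=IB'$, and $A_\fp/I\to B'/IB'$ is an \'etale neighborhood. So
$\psi:A_\fp\to B'$ is unramified, with trivial residue extension. Since
$A$ is a catenary domain, both rings have dimension
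$\operatorname{ht}I+\dim B'/IB'$, and so $\psi$ is injective. As $A_\fp$
is normal, $\psi$ is essentially \'etale \cite[I.9.5]{SGA1}.

(2) If $A_0$ is a field then so is $B_\fq$. Otherwise let $\fq$ lie over
the generic point of $\Spec A_\Phi$. Set $\Lambda=A_\Phi$ if $m\in\Phi$,
and $\Lambda=V[\Phi]$ otherwise. In both cases there is an evident map
$\Lambda\to A$ whose composite with $A\to A_\Phi$ is onto.

The closed point of $\Spec B$ lies over a point of $\Spec A_\Phi$, hence
over a point of $\Spec\Lambda$. Let $\Lambda^h$ be the henselian
ind-\'etale local $\Lambda$-algebra at that point with the same residue
field as $B$. Since $B$ is henselian, there is a map $\Lambda^h\to B$
over $\Lambda\to A$. It induces an isomorphism
\[
\Lambda^h\otimes_\Lambda A_\Phi\cong B\otimes_AA_\Phi,
\]
because both sides are the henselian ind-\'etale local $A_\Phi$-algebra
with that residue field. Let $S$ be the localization of $\Lambda^h$ at
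the inverse image of $\fq$. Then $S$ and $B_\fq$ have the same residue
field. Both $B_\fq$ and $A'=S\otimes_\Lambda A$ are ind-\'etale over
$A$, so $B_\fq$ is ind-\'etale over $A'$. It is therefore a filtered
colimit of \'etale neighborhoods of a local ring of $A'$.

We claim that $A'$ is a field or a toric ring. Split $L$ so that
$C+\R\Phi=\R\Phi\times D'$. If $m\in\Phi$, then $S$ is a field and
$A'=S[D']$. If $m\notin\Phi$, then $S$ is a discrete valuation ring with
uniformizer $\pi$, and $A'=S[D']/(\epsilon\chi^{em'}-\pi)$ with
$\epsilon\in S^\times$, $e\ge1$ and $m'$ primitive. This is a toric ring
over the discrete valuation ring $S[y]/(\epsilon y^e-\pi)$.

So Lemma \ref{lindel} applies at the special primes as well. The
induction on height in (1) now goes through at every prime, with no
hypothesis.
\end{proof}

\begin{cor}\label{logsmooth}
Unramified regular local rings have property \textup{(H)}. So does every
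centered henselian local $A_0$-algebra which is a filtered colimit of
smooth $A_0$-algebras.
\end{cor}

\begin{proof}
A local ring of a smooth $A_0$-algebra is a local ring of an \'etale
$A_0[\Z^s]$-algebra: choose \'etale coordinates, and add $1$ to those
which are not units. A ring as in the second assertion is a filtered
colimit of henselizations of centered rings of this kind. So that
assertion follows from Proposition \ref{strata} and Lemma
\ref{formal}(2).

By Popescu's theorem \cite[Tag 07GC]{Stacks}, an unramified regular
local ring is a filtered colimit of centered local rings of smooth
$A_0$-algebras, where $A_0$ is a prime field or $\Z_{(p)}$. Their
localizations at special primes are fields or discrete valuation rings,
so Proposition \ref{strata}(1) applies.
\end{proof}

\subsection{The main theorems}
We now allow $M$ to be any cancellative, torsionfree monoid without
nontrivial units.

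\begin{thm}\label{monoids}
Let $B$ be a ring whose localizations at maximal ideals are as in
Corollary \ref{logsmooth}. If $M$ is seminormal, then
$H^1_\zar(B,G)\to H^1_\zar(B[M],G)$ is a bijection. For arbitrary $M$ it
becomes a bijection in the colimit along any infinite sequence of
dilations.
\end{thm}

\begin{proof}
The colimit of $M$ along a sequence of dilations is seminormal (see
\cite[\S3]{CHWW1}), so the first assertion implies the second. A
seminormal monoid is the directed union of its affine seminormal
submonoids. By (P3), it therefore suffices to show that a Zariski
locally trivial torsor $E$ over $B[M]$ is trivial when $B$ is local and
$M$ is affine and seminormal.

Let $L$ be the group completion of $M$ and $C$ its cone. By induction on
the rank, $E$ is trivial over $B[M\cap\Phi]$ for each facet $\Phi$ of
$C$. The projections onto the faces are commuting idempotent
endomorphisms of $B[M]$. As in the proof of Lemma \ref{interior}, Lemma
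\ref{retract} and (P1) show that $E$ is extended from $B[M_*]$, where
$M_*=\{0\}\cup(M\cap\Int C)$. Since $M$ is seminormal,
$M\cap\Int C=L\cap\Int C$ \cite[2.40]{BG}. So $M_*$ is a directed union
of positive normal affine monoids with group completion $L$. Now apply
Corollary \ref{logsmooth}.
\end{proof}

\begin{thm}\label{BQ}
Let $B$ be a regular local ring of mixed characteristic in which
$p=\epsilon x_1^{a_1}\cdots x_r^{a_r}$, as in Theorem \ref{BQ-intro}. If
$B$ is henselian, the conclusion of Theorem \ref{monoids} holds for $B$.
If $B$ is henselian, or $r\le2$, or $r=3$ and $p\ge5$, then all finitely
generated projective $B[t_1,\dots,t_n]$-modules are free.
\end{thm}

\begin{proof}
Since $\gcd(a_i)=1$, we may absorb $\epsilon$ into the $x_i$. Then $B$
is a centered algebra over the toric ring
\[
A_0=\Z_{(p)}[X_1,\dots,X_r]/(X_1^{a_1}\cdots X_r^{a_r}-p).
\]
Extend the $x_i$ to a regular system of parameters $x_1,\dots,x_d$. Let
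$A_1$ be the localization of $A_0[X_{r+1},\dots,X_d]$ at
$(X_1,\dots,X_d)$. It is an excellent regular local ring of dimension
$d$ with residue field $\mathbb F_p$. The map $A_1\to B$ sends a regular
system of parameters to another, so it is flat, and its closed fiber is
a separable field extension. By Andr\'e's theorem \cite{An} it is a
regular homomorphism. By Popescu's theorem, $B$ is a filtered colimit of
smooth $A_0$-algebras.

If $B$ is henselian, Theorem \ref{monoids} applies. Taking $G=GL_j$ and
$M=\N^n$ gives the statement about projective modules.

In the other two cases, take again $G=GL_j$ and $M=\N^n$. By Lemma
\ref{formal}(2), we may assume that $B$ is a centered local ring of an
\'etale $A_0[\Z^s]$-algebra. The strata have codimension at most $r$, so
the localizations of $B$ at special primes are regular of dimension at
most $r$. For $r\le2$ they have property (H) by the theorem of Horrocks,
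Murthy, Quillen and Suslin \cite[Chapter V]{Lam}. For $r=3$ and $p\ge5$
they have it by Rao's theorem \cite{Rao}, which extends from one
variable to several by Quillen's induction \cite[V.1]{Lam}. Proposition
\ref{strata}(1) completes the proof.
\end{proof}

\begin{rem}\label{remaining}
The henselian hypothesis was used only in Proposition \ref{strata}(2),
to lift the residue field of $B_\fq$ to a field or discrete valuation
ring $S\subset B_\fq$. By Proposition \ref{strata}(1), the Bass--Quillen
conjecture for all semistable local rings is reduced to the case
$p=x_1\cdots x_d$ with $d=\dim B$. We do not know how to treat this case
when $d\ge4$ and no such $S$ exists.
\end{rem}

\end{document}
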